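\documentclass[11pt,reqno]{amsart}
\usepackage[margin=33mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz-cd,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\kk}{\mathbf k}
\newcommand{\A}{\mathbb A}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Hom}{\mathcal{H}om}
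\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Fact}{Fact}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\VA}{VA}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\uAlg}{\underline{\Alg}}
\newcommand{\uFact}{\underline{\Fact}}

\begin{document}

\title[Dunn additivity for factorization algebras]{Dunn additivity for Beilinson--Drinfeld\\ factorization algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dunn's additivity theorem identifies $E_{m+n}$-algebras with $E_m$-algebras in $E_n$-algebras. We prove its analog for the factorization algebras of Beilinson and Drinfeld. For separated schemes $X$ and $Y$ of finite type, a unital factorization algebra on $X\times Y$ is the same thing as a unital factorization algebra on $X$ with values in unital factorization algebras on $Y$. No smoothness, holonomicity or local constancy is assumed.

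The theorem holds for $\mathcal D$-modules, for $\ell$-adic sheaves, and for compactly generated factorization categories whose unit functors preserve compact objects. It implies that an $n$-dimensional vertex algebra is an $n$-fold iterated one-dimensional vertex algebra. The proof glues along open sets similar to those which underlie the polysimplicial model of Felder, Gui and Young.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
We show here that a factorization algebra on a product of algebraic varieties can be assembled one factor at a time.

The model for such a statement is Dunn's theorem \cite{Dunn}, in the form given by Lurie \cite[Theorem 5.1.2.2]{HA}: an $E_{m+n}$-algebra is an $E_m$-algebra in $E_n$-algebras. It reduces the local operators of a topological field theory in $n$ dimensions to $n$ compatible associative products.

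In algebraic geometry the part of $E_n$-algebras is played by the factorization, or chiral, algebras of Beilinson and Drinfeld \cite{BD}. The translation-equivariant ones on the affine line are vertex algebras. Francis and Gaitsgory extended the theory to all dimensions \cite{FG}, and explicit models on $\A^n$ have appeared recently \cite{FGY,GWW}. This raises the \emph{additivity problem}: is a factorization algebra on $X\times Y$ just a factorization algebra on $X$ in factorization algebras on $Y$? As far as we know, the answer was unknown even for $X=Y=\A^1$.

The difficulty is that an iterated algebra only has values on rectangular grids of points. It does not visibly describe the collision of two points approaching each other along a slanted line. In topology one overcomes this by shrinking and moving discs. In the Zariski topology nothing can be shrunk, and the $\mathcal D$-modules which come from vertex algebras are usually far from holonomic. We prove that additivity holds nevertheless, for unital algebras.

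\subsection{Overview}

\subsubsection*{Iterated factorization algebras}
A unital factorization algebra $A$ on $X$ attaches a complex $A_I$ on $S$ to each finite set $I$ of $S$-points of $X$. There are maps $A_I\to A_J$ for $I\subset J$, and isomorphisms $A_I\otimes A_J\simeq A_{I\sqcup J}$ when $I$ and $J$ never meet. The complexes may be replaced by objects of any \emph{sheaf theory} $\cV$; see Section \ref{sec:def}.

If $X=X_1\times\dots\times X_n$, we call a set of the form $I_1\times\dots\times I_n$ a \emph{box}. Keeping only the values of $A$ on boxes gives an object which factorizes in each variable separately. Our main result says that nothing is lost, and that all such objects occur.

\begin{thm*}[Theorem \ref{thm:main}]
Restriction to boxes is an equivalence of symmetric monoidal $\infty$-categories
\[
\Fact(X_1\times\dots\times X_n;\cV)\xrightarrow{\ \sim\ }
\Fact\bigl(X_1;\uFact(X_2;\cdots\uFact(X_n;\cV)\cdots)\bigr).
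\]
\end{thm*}

Here $\uFact$ denotes factorization algebras in families. We work over a base stack, so the theorem includes equivariant algebras. The statement about vertex algebras is Corollary \ref{cor:VA}.

\subsubsection*{Separating points one direction at a time}
Separating points by direction is the idea behind the polysimplicial model of Felder, Gui and Young \cite{FGY}. Two points of $\A^n$ are distinct exactly when they differ in some coordinate. So one can cover the configuration space of $k$ points by choosing, for each pair, a nonempty set of directions in which that pair is separated. These choices are the faces of the polysimplex $\triangle_{n-1}^{\times\binom k2}$. On each of the resulting open sets, the geometry is a product of one-dimensional geometries. In \cite{FGY} this is used to model derived functions on configuration space.

We use similar open sets, indexed by a partition in each factor, to glue algebraic structures, and we allow the empty set of directions, so as to reach the diagonals too. On each open set the points fall into clusters, and both kinds of algebra become plain diagrams. One diagram is indexed by all subsets of a cluster, and the other by the boxes in a cluster. On the most degenerate stratum of the open set, a subset of a cluster is the same as its bounding box. Excision then recovers the first diagram from the second, by induction over the strata.

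\subsubsection*{The chiral bracket}
In Section \ref{sec:inverse} we give a formula for the inverse equivalence. For two points in $\A^n$ it expresses the chiral bracket in three steps: insert units at the other $2^n-2$ corners of the bounding box, integrate over $\triangle_{n-1}$, and take $n$ residues.

\subsection{Relation to the topological setting}
The additivity theorems known to us all concern topological spaces.
\begin{enumerate}[-]
\item Ginot \cite[Proposition 18]{Ginot} treats locally constant factorization algebras on manifolds.
\item Carmona and \v Svraka \cite{CS} treat constructible factorization algebras on manifolds with corners.
\item Berry \cite{Berry}, and Ayala and Berry \cite{AB}, drop local constancy and work with a hyperdescent form of the Weiss condition.
\end{enumerate}
In these results an algebra is a function of open sets. They do not apply to $\mathcal D$-modules on a variety, and we make no use of them.

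We do share with them the passage to product-shaped subsets, and the insertion of units, which goes back to Eckmann and Hilton. Lemma \ref{lem:cluster} is a finite analog of the extension to disjoint unions in \cite{KSW}. Graphs recording which points are separated are also central to Barwick's general framework \cite{Barwick}. The new step is the reconstruction from boxes by excision, which replaces every argument about small discs.

\subsection{Notations}
\begin{enumerate}[-]
\item $\kk$ --- the ground field
\item category, operad --- $\infty$-category and coloured $\infty$-operad, as in \cite{HTT,HA}
\item $\Alg_{\cP}(\cC)$ --- algebras over $\cP$ in $\cC$, with the pointwise tensor product
\item $\cP\otimes\cP'$ --- the Boardman--Vogt tensor product \cite[\S2.2.5, \S3.2.4]{HA}, so that $\Alg_{\cP\otimes\cP'}(\cC)=\Alg_{\cP}(\Alg_{\cP'}(\cC))$
\item $\cC_*:=\cC_{\one/}$ --- objects of a symmetric monoidal category with a map from the unit
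\item $\square K$ --- the smallest box containing a subset $K$ of a product
\end{enumerate}

\section{Factorization algebras with coefficients}\label{sec:def}

\subsection{Test schemes and points}
Fix an algebraic stack $B$ of finite type over $\kk$, with affine diagonal. The reader may take $B=\Spec\kk$; the choice $B=BG$ gives weakly $G$-equivariant algebras.

A \emph{test scheme} is a separated $\kk$-scheme of finite type with a map to $B$. Test schemes form a category $\cT$. A \emph{space} is a morphism $X\to B$ which is representable by separated schemes of finite type. Products of spaces are taken over $B$. We put
\[
X(S):=\{\text{maps }S_{\mathrm{red}}\to X\text{ over }B\}.
\]
Two elements of $X(S)$ agree on a closed subset of $S$, and they are equal if and only if this subset is all of $S$. Two subsets $I,J\subset X(S)$ are \emph{disjoint} if no element of $I$ agrees with an element of $J$ at any point of $S$.

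\subsection{Sheaf theories}
A \emph{coefficient system} is a presheaf $\cV$ of symmetric monoidal categories on $\cT$. We write $f^*$ for its pullback functors. A morphism in $\cV(S)$ is \emph{invertible over} $T\to S$ if its pullback to $T$ is invertible.

\begin{defn}
A coefficient system $\cV$ is a \emph{sheaf theory} if it is a Zariski sheaf and the following two excision axioms hold, for every open subscheme $j:W\hookrightarrow S$ with reduced closed complement $i:Z\hookrightarrow S$.
\begin{enumerate}[(E1)]
\item A morphism in $\cV(S)$ which is invertible over $W$ and over $Z$ is invertible.
\item For $M\in\cV(S)$, every morphism $L\to j^*M$ in $\cV(W)$ has a $j^*$-cartesian lift $\tilde L\to M$, and this lift is invertible over $Z$.
\end{enumerate}
\end{defn}

We shall use two consequences. By (E1) and induction, invertibility can be tested on the strata of a finite stratification. Moreover,
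\begin{equation}\label{eq:cart}
\text{a morphism is $j^*$-cartesian}\iff\text{it is invertible over $Z$.}
\end{equation}
Indeed, a morphism invertible over $Z$ differs from the cartesian lift of its restriction by a morphism invertible over both $W$ and $Z$.

\begin{prop}\label{prop:examples}
The following are sheaf theories.
\begin{enumerate}[(1)]
\item The derived category $\QCoh(S)$.
\item For algebraically closed $\kk$, the derived category of $\mathcal D$-modules (in characteristic zero) or of constructible $\ell$-adic sheaves ($\ell$ invertible in $\kk$), with $!$-pullback and $\otimes^!$.
\item The category of compactly generated stable $\QCoh(S)$-linear categories, with the continuous linear functors which preserve compact objects.
\end{enumerate}
\end{prop}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

\subsection{Factorization algebras}
Let $\cR_X(S)$ be the following operad. Its colours are the finite subsets of $X(S)$, including the empty one. There is one operation $(I_1,\dots,I_m)\to J$ if the $I_a$ are pairwise disjoint subsets of $J$, and there is none otherwise. Pulling back points makes $\cR_X$ a presheaf of operads on $\cT$.

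For any presheaf of operads $\cE$, let
\[
\Alg(\cE,\cV):=\lim_{T\to S}\Alg_{\cE(S)}(\cV(T))
\]
be the category of natural transformations $\cE\to\cV$; the limit is over the twisted arrow category. Performing the same construction on each slice $\cT_{/S}$ gives a coefficient system $\uAlg(\cE,\cV)$. It is the internal Hom for the objectwise tensor product of presheaves of operads. Hence $\Alg(-,\cV)$ takes colimits to limits, $\uAlg(\cE,\cV)$ is a Zariski sheaf whenever $\cV$ is, and
\begin{equation}\label{eq:curry}
\Alg(\cE,\uAlg(\cE',\cV))=\Alg(\cE\otimes\cE',\cV).
\end{equation}
Equivalences between such categories can be checked on their spaces of objects, provided we also do so with $\Fun([m],\cV)$ in place of $\cV$.

\begin{defn}\label{def:fact}
An object $A\in\Alg(\cR_X,\cV)$ is \emph{multiplicative} if
\[
A_{I_1}\otimes\dots\otimes A_{I_m}\to A_{I_1\cup\dots\cup I_m}
\]
is invertible for all $S$, all $m\ge0$, and all pairwise disjoint $I_1,\dots,I_m\subset X(S)$. The multiplicative objects are the \emph{unital factorization algebras} on $X$. They form a full symmetric monoidal subcategory $\Fact(X;\cV)$, and in the same way we obtain $\uFact(X;\cV)\subset\uAlg(\cR_X,\cV)$.
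\end{defn}

This is the operadic form of the definition by means of the unital Ran space; compare \cite[\S3.4]{BD}, \cite{Raskin} and \cite[Appendices B and C]{GLC}. In characteristic zero, with $B=\Spec\kk$ and $\cV=\QCoh$, the values of $A$ on the tautological points over $X^m$ are crystals, that is, $\mathcal D$-modules. This is because $X(S)$ depends only on $S_{\mathrm{red}}$. With the third theory of Proposition \ref{prop:examples} we get compactly generated unital factorization categories whose unit functors preserve compact objects.

\section{Main result: additivity}

\subsection{Restriction to boxes}
Fix spaces $X_1,\dots,X_n$ with product $X$. Suppose that we have a family of pairwise disjoint finite subsets of $X_r(S)$ for each $r$. Then the boxes formed from them are pairwise disjoint, since any two are separated in some direction. So $(I_1,\dots,I_n)\mapsto I_1\times\dots\times I_n$ defines a map
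\begin{equation}\label{eq:box}
\cR_{X_1}\otimes\dots\otimes\cR_{X_n}\to\cR_X .
\end{equation}
By \eqref{eq:curry}, the category
\[
\Fact(X_1,\dots,X_n;\cV):=\Fact\bigl(X_1;\uFact(X_2;\cdots\uFact(X_n;\cV)\cdots)\bigr)
\]
is the full subcategory of $\Alg(\bigotimes_r\cR_{X_r},\cV)$ of objects which are multiplicative in each variable. Products of sets distribute over disjoint unions, so restriction along \eqref{eq:box} preserves multiplicativity.

\begin{thm}\label{thm:main}
For every sheaf theory $\cV$, restriction to boxes is an equivalence of symmetric monoidal categories
\[
\Fact(X;\cV)\xrightarrow{\ \sim\ }\Fact(X_1,\dots,X_n;\cV).
\]
\end{thm}

The functor is symmetric monoidal by construction. We prove that it is an equivalence in two steps. Section \ref{sec:charts} writes both sides in terms of finite diagrams, and Section \ref{sec:proof} compares these diagrams one stratum at a time.

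\subsection{Higher-dimensional vertex algebras}
Let $G_n=\mathbb G_a^n$ act on $\A^n$ by translations. For a coefficient system $\cW$ over $\Spec\kk$, let $\VA_n(\cW)(S)$ be the category of $\cW$-valued unital factorization algebras on the space $S\times[\A^n/G_n]$ over the base $S\times BG_n$. This is again a coefficient system. In view of \cite[\S0.15]{BD}, we call the objects of $\VA_n(\QCoh)(\Spec\kk)$ (derived) \emph{$n$-dimensional vertex algebras}.

\begin{cor}\label{cor:VA}
For every sheaf theory $\cV$ we have $\VA_{m+n}(\cV)\simeq\VA_m(\VA_n(\cV))$. In particular $\VA_n(\cV)$ is obtained by applying $\VA_1$ to $\cV$ $n$ times.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:main} to $\A^m$ and $\A^n$ over $B=S\times BG_m\times BG_n$. The operad of the first factor is pulled back along $p:B\to S\times BG_m$. By adjunction we may therefore replace the coefficient system $\uFact(\A^n;\cV)$ by its direct image under $p$. The value of this direct image on $T$ is the category of factorization algebras on $\A^n$ over $T\times BG_n$, which is $\VA_n(\cV)(T)$. The last statement follows by induction.
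\end{proof}

\section{Charts and the faces of the polysimplex}\label{sec:charts}

\subsection{Charts}
A \emph{chart} $\alpha=(S;U_1,\dots,U_n)$ consists of a test scheme and finite subsets $U_r\subset X_r(S)$. We write $U=U_1\times\dots\times U_n\subset X(S)$. A morphism of charts $\alpha'\to\alpha$ is a map $f:S'\to S$ such that $U_r'\subset f^*U_r$ for all $r$.

Let $V$ be $U$ or one of the $U_r$. For $T\to S$, let $\cR^V(T)$ be the full suboperad of $\cR_X(T)$, or of $\cR_{X_r}(T)$, on the subsets of the image $V|_T$. These are presheaves on $\cT_{/S}$. Let
\[
\cF(\alpha)\subset\Alg(\cR^U,\cV),\qquad
\cG(\alpha)\subset\Alg\bigl(\textstyle\bigotimes_r\cR^{U_r},\cV\bigr)
\]
consist of the objects which are multiplicative, respectively multiplicative in each variable.

\begin{lem}\label{lem:charts}
The functor of Theorem \ref{thm:main} is the limit, over all charts, of the restriction functors $\cF(\alpha)\to\cG(\alpha)$.
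\end{lem}
\begin{proof}
Let $\cE$ be $\cR_X$ or $\bigotimes_r\cR_{X_r}$, and let $\cE^\alpha$ be $\cR^U$ or $\bigotimes_r\cR^{U_r}$ accordingly. Let $\Lambda(T)$ be the filtered poset of charts with underlying scheme $T$. Every finite subset of $X(T)$ lies in a box, and the tensor product of operads preserves colimits in each variable. Therefore
\[
\cE(T)=\colim_{\beta\in\Lambda(T)}\cE^\beta(T).
\]

Let $\cE^\alpha_!$ be the left Kan extension of $\cE^\alpha$ from $\cT_{/S}$ to $\cT$. Its value on $T$ is the coproduct of the operads $\cE^{g^*\alpha}(T)$ over all $g:T\to S$. So $(\colim_\alpha\cE^\alpha_!)(T)$ is the colimit of $\cE^{g^*\alpha}(T)$ over the category of pairs $(\alpha,g)$. The functor $(\alpha,g)\mapsto g^*\alpha$ from this category to $\Lambda(T)$ has the left adjoint $\beta\mapsto(\beta,\mathrm{id})$, so it is cofinal.

Thus $\cE=\colim_\alpha\cE^\alpha_!$, and $\Alg(\cE,\cV)=\lim_\alpha\Alg(\cE^\alpha,\cV)$, compatibly with \eqref{eq:box}. Each instance of multiplicativity involves finitely many points, and so is tested in some chart.
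\end{proof}

From now on we fix a chart $\alpha$.

\subsection{Types and clusters}
Let $\Pi$ be the finite lattice of tuples $\pi=(\pi_1,\dots,\pi_n)$, where $\pi_r$ is an equivalence relation on $U_r$, ordered by inclusion of relations. A \emph{$\pi$-cluster} of $U_r$ is a class of $\pi_r$. A $\pi$-cluster of $U$ is a product of such classes.

The \emph{type} $\pi(s)\in\Pi$ of a point $s\in S$ records which elements of each $U_r$ agree at $s$. Two elements of $U$ then agree at $s$ exactly when they lie in the same $\pi(s)$-cluster. Put
\[
S_\pi=\{s:\pi(s)\le\pi\},\qquad Z_\pi=\{s:\pi(s)=\pi\},\qquad
W_\pi=S_\pi\setminus Z_\pi=\bigcup_{\sigma<\pi}S_\sigma .
\]
The set $S_\pi$ is open in $S$. The set $Z_\pi$ is closed in $S_\pi$, and we give it the reduced structure. For $T\to S$, let $\pi(T)$ be the join of the types of the points in its image. Then
\begin{equation}\label{eq:adj}
T\to S\text{ factors through }S_\pi\iff\pi(T)\le\pi .
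\end{equation}

\begin{rem}
Take $S=(\A^n)^k$ and $U_r=\{z^r_1,\dots,z^r_k\}$. For $a<b$, let $F_{ab}$ be the set of directions $r$ for which $z^r_a$ and $z^r_b$ are not $\pi_r$-equivalent. Then $S_\pi$ is the locus where $z^r_a\ne z^r_b$ for all $r\in F_{ab}$. If every $F_{ab}$ is nonempty, these sets specify a face of $\triangle_{n-1}^{\times\binom k2}$. The boundary conditions of \cite{FGY} say precisely that a form takes values in $\cO(S_\pi)$ on that face. The remaining types extend this cover across the diagonals.
\end{rem}

\subsection{A finite description}
Let $V$ again be $U$ or $U_r$. Define an operad $\cP^V_\pi$ whose colours are the subsets of $V$. It has one operation $(K_1,\dots,K_m)\to K$ if the $K_a$ lie in $K$ and no $\pi$-cluster meets two of them, and none otherwise. If $\sigma\le\pi$ then $\cP^V_\pi\subset\cP^V_\sigma$. So $T\mapsto\cP^V_{\pi(T)}$ is a presheaf on $\cT_{/S}$, and $K\mapsto K|_T$ maps it to $\cR^V$.

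\begin{lem}\label{lem:present}
Let $\cW$ be a coefficient system on $\cT_{/S}$ which is a Zariski sheaf. Then
\[
\Alg(\cR^V,\cW)\to\Alg(\cP^V_{\pi(-)},\cW)
\]
is fully faithful. Its image consists of those $A$ such that $A_K\to A_{K'}$ is invertible over $T$ whenever $K\subset K'$ and $K|_T=K'|_T$.
\end{lem}
\begin{proof}
Let $\cQ(T)$ be defined like $\cP^V_\pi$, but requiring the $K_a|_T$ to be pairwise disjoint. Our map factors as $\cP^V_{\pi(T)}\subset\cQ(T)\to\cR^V(T)$.

Consider the inclusion. For $t\in T$, let $T_t$ be the preimage of $S_{\pi(t)}$. It is an open neighbourhood of $t$, and $\pi(T_t)=\pi(t)$. Subsets which are disjoint over $T$ are disjoint at $t$, so every operation of $\cQ(T)$ is an operation of $\cP^V_{\pi(T_t)}$. On nerves of categories of operators, the inclusion is thus, in each simplicial degree, a locally surjective monomorphism of presheaves of sets. Both sides have the same inert morphisms. Since $\cW$ is a sheaf, it follows that $\Alg(\cQ,\cW)\simeq\Alg(\cP^V_{\pi(-)},\cW)$.

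Now consider $q:\cQ(T)\to\cR^V(T)$. Taking preimages in $V$ is a map of operads in the other direction. It is a section of $q$, and it is right adjoint to $q$, with unit $K\subset q^{-1}qK$. Hence restriction along $q$ is fully faithful on algebras. Its image consists of the algebras which invert these unit maps, or equivalently all inclusions $K\subset K'$ with $qK=qK'$. Passing to the limit which defines $\Alg(-,\cW)$ gives the result.
\end{proof}

For a symmetric monoidal category $\cC$, let $\cM_\pi(\cC)$ be the category of multiplicative $\cP^U_\pi$-algebras in $\cC$. Let $\cM'_\pi(\cC)$ be the category of $\bigotimes_r\cP^{U_r}_\pi$-algebras which are multiplicative in each variable. Both are covariant in $\pi$ and preserve limits in $\cC$. Restriction to boxes is a natural functor $\cM_\pi\to\cM'_\pi$.

\begin{prop}\label{prop:finite}
The category $\cF(\alpha)$ is the full subcategory of
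\[
\lim_{\sigma\le\pi}\cM_\pi(\cV(S_\sigma))
\]
consisting of the objects which satisfy the following condition for every $\pi\in\Pi$.
\begin{enumerate}
\item[$(\mathrm D_\pi)$] If $K\subset K'$ meet the same $\pi$-clusters, then $A_K\to A_{K'}$ is invertible over $Z_\pi$.
\end{enumerate}
The category $\cG(\alpha)$ has the same description, with $\cM'_\pi$ in place of $\cM_\pi$ and with $(\mathrm D_\pi)$ imposed in each variable. The two descriptions are compatible with restriction to boxes.
\end{prop}

Here the limit is over the poset of intervals $[\sigma,\pi]$ in $\Pi$, with arrows from smaller intervals to larger ones.

\begin{proof}
By \eqref{eq:adj}, the functor $T\mapsto\pi(T)$ is left adjoint to $\pi\mapsto S_\pi$. So for any presheaf of operads $\cP$ on $\Pi$,
\[
\Alg(\cP_{\pi(-)},\cV)=\lim_{\sigma\le\pi}\Alg_{\cP_\pi}(\cV(S_\sigma)).
\]
Apply this to $\cP^U$ and to $\bigotimes_r\cP^{U_r}$. In the first case use Lemma \ref{lem:present} once. In the second, use it in each variable in turn, as \eqref{eq:curry} allows. It remains to match the conditions, and the argument is the same in both cases.

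If $K\subset K'$ meet the same $\pi$-clusters, they have the same restriction to $Z_\pi$. So the condition of Lemma \ref{lem:present} implies $(\mathrm D_\pi)$. Conversely, suppose that $K|_T=K'|_T$. Then $K$ and $K'$ meet the same $\pi(t)$-clusters for every $t\in T$. The conditions $(\mathrm D_\pi)$ make $A_K\to A_{K'}$ invertible on each stratum of the stratification of $T$ by type. By (E1) it is invertible over $T$.

Finally, subsets which are disjoint over $T$ define an operation of $\cP^V_{\pi(t)}$ for each $t\in T$, and the preimages of the $S_{\pi(t)}$ cover $T$. Invertibility is Zariski local. So multiplicativity is equivalent to multiplicativity of the $\cP^V_\pi$-algebra over $S_\pi$ for all $\pi$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Algebras on clusters}
Let $N^V_\pi$ be the poset of nonempty subsets of $V$ which lie in a single $\pi$-cluster. We abbreviate $N_\pi=N^U_\pi$. The boxes in $N_\pi$ form a full subposet
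\[
R_\pi\cong N^{U_1}_\pi\times\dots\times N^{U_n}_\pi .
\]
Clusters are boxes. So for $K\in N_\pi$, the bounding box $\square K$ is the least element of $R_\pi$ containing $K$.

\begin{lem}\label{lem:cluster}
There are equivalences, natural in $\cC$,
\[
\cM_\pi(\cC)\simeq\Fun(N_\pi,\cC_*),\qquad \cM'_\pi(\cC)\simeq\Fun(R_\pi,\cC_*).
\]
Under them, restriction to boxes becomes restriction from $N_\pi$ to $R_\pi$.
\end{lem}
\begin{proof}
All our operads are unital, so replacing $\cC$ by $\cC_*$ does not change their algebras \cite[Proposition 2.3.1.9]{HA}. We may thus assume that the unit of $\cC$ is initial. We claim that multiplicative $\cP^V_\pi$-algebras in $\cC$ are then identified with $\Fun(N^V_\pi,\cC)$ by passing to the underlying functor.

Let $\mathcal N\subset\cP^V_\pi$ be the full suboperad on the colours in $N^V_\pi$. It has a unique nullary operation at each colour. It has no operation of arity at least two, since the inputs would lie in the same cluster. So an $\mathcal N$-algebra is a functor $N^V_\pi\to\cC_*=\cC$.

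Consider operadic left Kan extension along $\mathcal N\subset\cP^V_\pi$ \cite[\S3.1.3]{HA}. Its value at $K$ is a colimit over the operations $(K_1,\dots,K_m)\to K$ with $K_a\in N^V_\pi$. This category has a terminal object, namely the family of nonempty intersections $K\cap c$ with the clusters $c$. So the extension exists for every $\cC$. It is fully faithful, because $\mathcal N$ is a full suboperad. Its image consists of the algebras for which every map
\begin{equation}\label{eq:split}
\bigotimes_{c:\,K\cap c\ne\emptyset}A_{K\cap c}\to A_K
\end{equation}
is invertible. By two-out-of-three, these are exactly the multiplicative algebras. This proves the claim.

The case $V=U$ is the first equivalence. The equivalence of the claim is symmetric monoidal, and the unit of $\Fun(N^V_\pi,\cC)$ is again initial. So we may apply the claim to $U_n,\dots,U_1$ in turn, which gives the second equivalence. Both are given by underlying functors, whence the last statement.
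\end{proof}

\subsection{Gluing across one stratum}
Fix $\pi$, and let $j:W_\pi\hookrightarrow S_\pi$ be the inclusion. For a poset $N$, let $\Fun^Z(N,\cV(S_\pi)_*)$ be the category of functors which send every arrow to a morphism invertible over $Z_\pi$.

\begin{lem}\label{lem:glue}
The following square of categories is cartesian:
\[
\begin{tikzcd}
\Fun^Z(N_\pi,\cV(S_\pi)_*)\arrow[r,"j^*"]\arrow[d] & \Fun(N_\pi,\cV(W_\pi)_*)\arrow[d]\\
\Fun^Z(R_\pi,\cV(S_\pi)_*)\arrow[r,"j^*"] & \Fun(R_\pi,\cV(W_\pi)_*).
\end{tikzcd}
\]
\end{lem}
\begin{proof}
Write $N=N_\pi$ and $R=R_\pi$. Axiom (E2) and the equivalence \eqref{eq:cart} pass to objects under $\one$, since maps from $\one$ lift uniquely along cartesian morphisms. They also pass to functor categories, where cartesian morphisms are the objectwise cartesian ones \cite[Proposition 3.1.2.1]{HTT}.

The map $\square:N\to R$ is left adjoint to the inclusion. Therefore restriction to $R$ is left adjoint to $L\mapsto L\circ\square$, and the unit of this adjunction is $A\to A\circ\square$.

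\emph{Full faithfulness.} Let $A,A'$ lie in the upper left corner. The morphism $A'\to A'\circ\square$ is invertible over $Z_\pi$, so it is cartesian by \eqref{eq:cart}. Hence
\begin{align*}
\Map(A,A')&=\Map(A,A'\circ\square)\times_{\Map(j^*A,\,j^*A'\circ\square)}\Map(j^*A,j^*A')\\
&=\Map(A|_R,A'|_R)\times_{\Map(j^*A|_R,\,j^*A'|_R)}\Map(j^*A,j^*A').
\end{align*}
This is the mapping space in the fibre product.

\emph{Essential surjectivity.} Take $L$ in the lower left corner, $C$ in the upper right corner, and an isomorphism $C|_R\simeq j^*L$. By (E2), the morphism
\[
C\to C\circ\square\simeq j^*(L\circ\square)
\]
has a cartesian lift $A\to L\circ\square$, which is invertible over $Z_\pi$. Since $L$ lies in $\Fun^Z$, so does $A$. We have $j^*A\simeq C$ by construction. The restriction $A|_R\to L$ is a cartesian lift of the given isomorphism, and so is itself an isomorphism. Thus $A$ maps to the given object of the fibre product.
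\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:charts}, it suffices to show that $\cF(\alpha)\to\cG(\alpha)$ is an equivalence for our fixed chart.

For a downward closed subset $\Sigma\subset\Pi$, define $\cF(\Sigma)$ and $\cG(\Sigma)$ as in Proposition \ref{prop:finite}, using only the intervals in $\Sigma$ and the conditions $(\mathrm D_\pi)$ for $\pi\in\Sigma$. We show by induction on $|\Sigma|$ that $\cF(\Sigma)\to\cG(\Sigma)$ is an equivalence. The case $\Sigma=\Pi$ is what we need. For $\Sigma=\emptyset$ both categories are a point. Otherwise choose a maximal element $\pi\in\Sigma$, and let $\Sigma'=\Sigma\setminus\{\pi\}$.

The poset of intervals in $\Sigma$ is the union of two upward closed subsets:
\[
P=\{[\sigma,\pi]:\sigma\le\pi\},\qquad Q=\{\text{all intervals except }[\pi,\pi]\}.
\]
A limit over it is therefore the fibre product of the limits over $P$ and $Q$, taken over the limit over $P\cap Q$. We compute these three limits for the diagram of Proposition \ref{prop:finite}.
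\begin{enumerate}[-]
\item The poset $P$ has the initial object $[\pi,\pi]$. The limit over it is $\cM_\pi(\cV(S_\pi))$.
\item The open sets $S_\sigma$ with $\sigma<\pi$ cover $W_\pi$, and $S_\sigma\cap S_{\sigma'}=S_{\sigma\wedge\sigma'}$. By Zariski descent, the limit over $P\cap Q$ is $\cM_\pi(\cV(W_\pi))$.
\item The limit over $Q$ equals the limit over the intervals in $\Sigma'$. Indeed, for $\sigma<\pi$, the intervals in $\Sigma'$ contained in $[\sigma,\pi]$ are the intervals of the poset $\{\tau:\sigma\le\tau<\pi\}$. That poset has a least element, so its poset of intervals is weakly contractible. The inclusion into $Q$ is thus coinitial.
\end{enumerate}
The same computation applies to $\cM'$.

By \eqref{eq:split}, condition $(\mathrm D_\pi)$ holds if and only if it holds for subsets of a single cluster. Under Lemma \ref{lem:cluster} it therefore becomes the condition defining $\Fun^Z$, and likewise in the iterated case. We obtain
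\begin{align*}
\cF(\Sigma)&=\cF(\Sigma')\times_{\Fun(N_\pi,\cV(W_\pi)_*)}\Fun^Z(N_\pi,\cV(S_\pi)_*),\\
\cG(\Sigma)&=\cG(\Sigma')\times_{\Fun(R_\pi,\cV(W_\pi)_*)}\Fun^Z(R_\pi,\cV(S_\pi)_*).
\end{align*}
By Lemma \ref{lem:glue}, the first line equals
\[
\cF(\Sigma')\times_{\Fun(R_\pi,\cV(W_\pi)_*)}\Fun^Z(R_\pi,\cV(S_\pi)_*).
\]
So $\cF(\Sigma)\to\cG(\Sigma)$ is a base change of $\cF(\Sigma')\to\cG(\Sigma')$, which is an equivalence by induction.
\end{proof}

\begin{rem}
Unitality supplies the maps $A_K\to A_{\square K}$ on which the proof rests, and we assert nothing about non-unital algebras. Nor does the theorem cover arbitrary presentable factorization categories, for which (E1) fails. For example, $\QCoh_Z(S)\times\QCoh(W)\to\QCoh(S)$ is an equivalence over $W$ and over $Z$, but not in general over $S$.
\end{rem}

\section{The inverse equivalence and the chiral bracket}\label{sec:inverse}

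In this section $\cV$ is one of the theories (1) and (2) of Proposition \ref{prop:examples}. These are stable, and direct images along open embeddings exist and commute with pullback.

\subsection{A formula for the inverse}
Fix a chart and a subset $K\subset U$. For $\pi\in\Pi$, put
\[
K^\pi:=\bigcup_c\square(K\cap c),
\]
where $c$ runs over the $\pi$-clusters which meet $K$. This set contains $K$ and increases with $\pi$. Let $j_\sigma:S_\sigma\hookrightarrow S$ be the inclusion.

\begin{prop}\label{prop:formula}
For $A\in\Fact(X;\cV)$, there are natural isomorphisms
\[
A_K\simeq\lim_{\sigma\le\pi}j_{\sigma*}j_\sigma^*A_{K^\pi},
\qquad
j_\sigma^*A_{K^\pi}\simeq\bigotimes_c j_\sigma^*A_{\square(K\cap c)} .
\]
\end{prop}
\begin{proof}
The second isomorphism is multiplicativity, because distinct $\pi$-clusters are disjoint over $S_\sigma$.

The inclusions $K\subset K^\pi$ give a map from $A_K$ to the limit. The limit is finite, so by (E1) we may check invertibility after pulling the diagram back to each stratum $Z_\tau$. By base change, the term at $[\sigma,\pi]$ becomes $A_{K^\pi}|_{Z_\tau}$ if $\tau\le\sigma$, and zero otherwise. The intervals with $\tau\le\sigma$ form a downward closed set, so the limit may be taken over these alone.

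The projection $[\sigma,\pi]\mapsto\pi$ from this set to $\{\pi\ge\tau\}$ is coinitial, since the intervals contained in $[\tau,\pi]$ form a poset with a greatest element. The limit is therefore $A_{K^\tau}|_{Z_\tau}$. But $K$ and $K^\tau$ have the same restriction to $Z_\tau$.
\end{proof}

Every term of this diagram is built from values of the iterated algebra, and so are the arrows. To see this, let $\pi\le\pi'$ and let $c'$ be a $\pi'$-cluster. Over $S_\pi$, factorizing in each variable splits $\square(K\cap c')$ into its intersections with the $\pi$-clusters $c$. On each of these cells, the arrow is given by an inclusion of boxes if $c$ meets $K$, and by the unit if it does not.

\subsection{Two points in affine space}

\begin{exmp}
Let $\kk$ have characteristic zero, and take $X=\A^n$ and $\cV=\QCoh$. Let $p,q$ be the tautological points over $S=X\times X$. Their bounding box $U$ has $2^n$ corners. Let $j$ be the inclusion of the complement of the diagonal $\Delta$. The chiral bracket of $A$ is the boundary map
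\[
j_*j^*(A_p\otimes A_q)\simeq j_*j^*A_{\{p,q\}}\to R\Gamma_\Delta(A_{\{p,q\}})[1].
\]
The map $A_{\{p,q\}}\to A_U$ is invertible over $\Delta$, so it induces an isomorphism on $R\Gamma_\Delta$. By \cite{FGY}, the functor $j_*j^*$ is computed by tensoring with the algebra $\mathbf P^2_{\A^n}$ of forms on $\triangle_{n-1}$ with boundary conditions. The bracket is thus the composite
\[
\mathbf P^2_{\A^n}\otimes(A_p\otimes A_q)\to\mathbf P^2_{\A^n}\otimes A_U\to R\Gamma_\Delta(A_U)[1].
\]

Consider the open set attached to a face $F\subset\{1,\dots,n\}$ of $\triangle_{n-1}$. There $A_U$ is a tensor product over $2^{|F|}$ smaller boxes. The first arrow includes $p$ and $q$ in two opposite boxes, and puts the unit in all the others.

The second arrow is induced by the boundary map $\mathbf P^2_{\A^n}\to H^n_\Delta(\cO)[1-n]$. This map integrates over $\triangle_{n-1}$ and takes the polar part in all $n$ directions. For the unit algebra the first arrow is the identity. We then recover the residue bracket $\mu_2$ of \cite{FGY}, up to sign, shift and the passage to right $\mathcal D$-modules.
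\end{exmp}

\appendix
\section{Proof of Proposition \ref{prop:examples}}\label{app}

\subsection{Sheaves}
The theories in (1) and (2) are stable and satisfy Zariski descent. In each of them $j^*$ has a right adjoint $j_*$, with $j^*j_*=\mathrm{id}$ and $i^*j_*=0$. (In (2) our $i^*$ is the functor usually written $i^!$.) Hence
\[
\tilde L=M\times_{j_*j^*M}j_*L
\]
is the lift required by (E2).

In (2), axiom (E1) follows from the triangle $i_*i^!\to\mathrm{id}\to j_*j^*$. In (1), suppose that $j^*M=0$ and $i^*M=0$. Then $M=M\otimes R\Gamma_Z\cO_S$. As $S$ is noetherian, $R\Gamma_Z\cO_S$ is built from objects $i_*N$ by shifts, extensions and filtered colimits. Since $M\otimes i_*N=i_*(i^*M\otimes N)=0$, we get $M=0$.

\subsection{Categories}
Passing to compact objects identifies the theory in (3) with that of small idempotent complete stable categories with an action of $\Perf(S)$. It satisfies Zariski descent, because linear categories do, and because compact generation and compactness are Zariski local conditions \cite{Toen}, \cite[Chapter 10 and Appendix D]{SAG}.

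Such a category $\mathcal B$ is enriched in $\QCoh(S)$. For $f:T\to S$, the objects $f^*b$ generate $f^*\mathcal B$ as a thick $\Perf(T)$-submodule, and
\begin{equation}\label{eq:hom}
\Hom(f^*b,f^*b')=f^*\Hom(b,b')\qquad(b\in\mathcal B,\ b'\in\mathrm{Ind}\,\mathcal B).
\end{equation}

For (E1), let $F:\mathcal A\to\mathcal B$ be an equivalence over $W$ and over $Z$. By \eqref{eq:hom} and (E1) for $\QCoh$, it is fully faithful. Suppose that $b'\in\mathrm{Ind}\,\mathcal B$ satisfies $\Hom(Fa,b')=0$ for all $a$. Then \eqref{eq:hom} gives $j^*b'=0$ and $i^*b'=0$. Using \eqref{eq:hom} and (E1) for $\QCoh$ again, we find that $\Hom(b,b')=0$ for all $b\in\mathcal B$, so $b'=0$. Thus the image of $F$ generates, and $F$ is an equivalence.

For (E2), we use Thomason's method of extending objects from an open subset. Let $\phi:\mathcal L\to j^*\mathcal B$ be a $\Perf(W)$-linear functor. Form the fibre product of $\Perf(S)$-linear categories
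\[
\mathcal A=\mathcal B\times_{j^*\mathcal B}\mathcal L .
\]
Its enriched Homs are
\[
\Hom_{\mathcal A}=\Hom_{\mathcal B}\times_{j_*j^*\Hom_{\mathcal B}}j_*\Hom_{\mathcal L}.
\]
So by \eqref{eq:hom} the functors $j^*\mathcal A\to\mathcal L$ and $i^*\mathcal A\to i^*\mathcal B$ are fully faithful. We check that they are equivalences.

The category $j^*\mathcal B$ is the idempotent completion of a Verdier quotient of $\mathcal B$ \cite{TT}. Hence $x\oplus x[1]$ lifts to $\mathcal B$ for every $x\in j^*\mathcal B$. Taking $x=\phi(l)$, we see that $l\oplus l[1]$ lifts to $\mathcal A$ for every $l\in\mathcal L$. So $j^*\mathcal A\simeq\mathcal L$.

Next choose $P\in\Perf(S)$ with support $Z$. Then $i^*P$ has full support, so it generates $\Perf(Z)$ as a thick ideal \cite[Lemmas 3.4 and 3.14]{Thomason}. For $b\in\mathcal B$, the pair $(b\otimes P,0)$ is an object of $\mathcal A$, and $i^*b$ lies in the thick submodule generated by $i^*(b\otimes P)$. So $i^*\mathcal A\simeq i^*\mathcal B$.

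Finally, restriction of scalars is right adjoint to $j^*$. The universal property of the fibre product therefore says that $\mathcal A\to\mathcal B$ is a $j^*$-cartesian lift of $\phi$. \qed

\end{document}
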